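\documentclass{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\pat}{\partial_t}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ma}{{\rm Ma}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\weak}{\rightharpoonup}

\title{The Hall--Vinen--Bekarevich--Khalatnikov limit\\ of the Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
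\maketitle

\begin{abstract}
We derive the zero-temperature Hall--Vinen--Bekarevich--Khalatnikov (HVBK) system, the standard coarse-grained model of a superfluid filled with vortex lines, from the three-dimensional Gross--Pitaevskii equation. It arises as a low Mach number limit when the number of lines has the critical order $|\log\ep|$, and it differs from the Euler system by the tension of the lines. For arbitrary data of critical energy, every limit is a global dissipative solution. As long as a regular solution exists, it is the limit, both for well-prepared data and for ill-prepared data carrying sound of leading-order energy. We construct regular solutions, locally in time, and matching data for every smooth bundle of closed vortex lines. No symmetry is assumed.
\end{abstract}

\section{Introduction}

A superfluid at zero temperature is described by the Gross--Pitaevskii equation
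\begin{equation}\label{GP}
2{\rm i}N\pat\psi+\Delta\psi=\frac1{\ep^2}(|\psi|^2-1)\psi\qquad\mbox{in }(0,\infty)\times\R^3 .
\end{equation}
The unknown $\psi$ is complex valued, and its zero set consists of quantized vortex lines with cores of radius $\ep$. The parameter $N=N_\ep$ is the typical number of lines crossing a unit area. It enters \eqref{GP} only through the unit of time. We normalize the energy as
$$
E_\ep(\psi)=\frac1{N^2}\int_{\R^3}\Big[\frac12|\nabla\psi|^2+\frac{(|\psi|^2-1)^2}{4\ep^2}\Big]\dd x .
$$
By G\'erard \cite{Ge}, every datum of finite energy generates a unique global solution which is continuous in the energy space and conserves the energy. The flow is continuous and propagates higher regularity.

The mean flow induced by the lines contributes $O(1)$ to $E_\ep$, and the self-energy of the lines contributes $O(|\log\ep|/N)$. This paper concerns the {\it critical regime}, in which the two are comparable. Throughout,
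\begin{equation}\label{regime}
k=|\log\ep|,\qquad N=k/2,\qquad \ep\to0 .
\end{equation}
The factor $1/2$ only fixes the units of velocity and time.

For $|\log\ep|\ll N\ll1/\ep$ the self-energy is negligible, and Serfaty \cite{Se} proved convergence to the incompressible Euler system in two and three dimensions. In the plane, Jerrard and Spirn \cite{JSp} obtained the same limit for slowly growing $N$. In three dimensions with $N\lesssim|\log\ep|$ the self-energy is proportional to the length of the lines, so it exerts a force. For a single filament this force leads to the binormal flow. Jerrard \cite{Je} justified that law for round rings and gave conditional results for other shapes, and Jerrard and Smets \cite{JSm2} treated finitely many nearly parallel filaments. Recently, del Pino, Juneman, Musso and Wei \cite{PJMW} constructed solutions with one filament following a prescribed smooth binormal flow. In the critical regime, Baldo, Jerrard, Orlandi and Soner \cite{BJOS} identified the $\Gamma$-limit of the energy. As far as we know, the limit of the dynamics in this regime has not been derived. This is the problem solved here.

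Our strategy is the one used by B\v rezina and M\'acha \cite{BM} for the low stratification limit of the complete Euler system; see also \cite{BDS,BF,FKM}. One does not identify the limit of the momentum flux. It is enough that its {\it concentration defect} is bounded linearly by the {\it dissipation defect} of the energy. A relative energy inequality then removes both, while the sound is subtracted with the help of dispersive estimates. In \cite{BM} the linear bound is part of the definition of a solution. Here the line energy is itself a concentration, so the bound is needed for what remains after the energy and the stress of the lines are taken away. Proving this is our main task.

\subsection{The critical regime and the target system}

A line with unit tangent $\xi$ carries the circulation $2\pi/N$ of the normalized velocity. Up to a pressure, it carries the stress $\pi kN^{-2}(I-\xi\otimes\xi)$ per unit length. Locally parallel lines with mean vorticity $\omega=\curl u$ thus produce the stress $|\omega|(I-\xi\otimes\xi)$, where $\xi=\omega/|\omega|$. The expected limit is therefore
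\begin{equation}\label{HVBK}
\pat u+\diver(u\otimes u)+\nabla\Pi=\diver\Big(\frac{\omega\otimes\omega}{|\omega|}\Big),\qquad \diver u=0,\qquad \omega=\curl u .
\end{equation}
This is the HVBK system without normal fluid \cite{HV,BK,Ho}. Its energy is
$$
\mathcal H(u)=\frac12\int_{\R^3}|u|^2\dd x+|\curl u|(\R^3),
$$
which is the functional found in \cite{BJOS}. We denote by $K$ the Biot--Savart kernel, $K(x)y=y\times x/(4\pi|x|^3)$.

\begin{Definition}
A {\em regular solution} to \eqref{HVBK} on $[0,T]$ is a solution $U\in C^5([0,T]\times\R^3)$ such that $\Omega=\curl U$ has compact support, $U=K*\Omega$, and $\Omega=|\Omega|\tau$ for a field $\tau\in C^5_c([0,T]\times\R^3;\R^3)$ of unit length in a neighborhood of $\supp\Omega$.
\end{Definition}

\subsection{Conservative variables}

Put $\Ma=\sqrt2\,\ep N$ and
$$
\vr=|\psi|^2,\quad s=\frac{\vr-1}{\Ma},\quad m=\frac{{\rm Im}(\overline\psi\nabla\psi)}N,\quad v=\frac m{|\psi|},\quad
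\T=\frac{{\rm Re}(\nabla\psi\otimes\nabla\overline\psi)}{N^2},
$$
with $v=0$ where $\psi=0$. Then $v\otimes v\le\T$ and $E_\ep=\frac12\int(\tr\T+s^2)\dd x$. The balance laws
\begin{equation}\label{cons}
\pat\vr+\diver m=0,\qquad
\pat m+\diver\T+\nabla\Big(\frac s\Ma+\frac{s^2}2-\frac{\Ma}{4N^2}\Delta s\Big)=0
\end{equation}
hold for smooth solutions and, by approximation, for all solutions of finite energy. Thus $\Ma$ is the Mach number.

We write $P$ for the Helmholtz projection onto solenoidal fields, $Q=I-P$, $\|\cdot\|_p$ for the $L^p$ norm and $\langle\cdot,\cdot\rangle$ for the spatial pairing. The constants in $\lesssim$ and those denoted by $C$ are independent of $\ep$, but may depend on the data and on fixed test functions. Constants denoted by $c$ are absolute. The index $\ep$ is often omitted.

\subsection{Dissipative solutions to the target system}

\begin{Definition}
Let $E\ge0$. A solenoidal field $u\in C_{weak}([0,\infty);L^2(\R^3))$ is a {\em dissipative solution} to \eqref{HVBK} with energy $E$ if the following holds.
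\begin{itemize}
\item For every $t\ge0$, $\omega_t=\curl u(t)$ is a finite measure, with polar decomposition $\omega_t=\xi|\omega_t|$, and
$\mathcal D(t):=E-\mathcal H(u(t))\ge0$.
\item There is a matrix-valued measure $\mu_C$ such that
\begin{equation}\label{weak}
\Big[\langle u,\varphi\rangle\Big]_0^{t_1}=\int_0^{t_1}\Big(\langle u,\pat\varphi\rangle+\langle u\otimes u,\nabla\varphi\rangle-\int\xi\otimes\xi:\nabla\varphi\dd|\omega_t|\Big)\dd t+\int_{[0,t_1]\times\R^3}\nabla\varphi:{\rm d}\mu_C
\end{equation}
for all $t_1\ge0$ and all solenoidal $\varphi\in C_c^\infty([0,\infty)\times\R^3;\R^3)$.
\item For every bounded interval $J$,
\begin{equation}\label{defect}
|\mu_C|(J\times\R^3)\le c\int_J\mathcal D(t)\dd t .
\end{equation}
\end{itemize}
\end{Definition}

The integrals against $|\omega_t|$ are Borel functions of $t$, as one sees by mollifying $u$ and using the continuity theorem of Reshetnyak.

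\subsection{Initial data}

We assume that the data $\psi_{0,\ep}$ satisfy
\begin{equation}\label{IC}
E_\ep(\psi_{0,\ep})\to E_0<\infty,\qquad v_\ep(0)\weak v_0,\quad s_\ep(0)\weak s_0\quad\mbox{weakly in }L^2(\R^3).
\end{equation}
Any family with bounded energy has such a subsequence. We set
\begin{equation}\label{IC2}
u_0=Pv_0,\qquad E_{ac}=\tfrac12\|Qv_0\|_2^2+\tfrac12\|s_0\|_2^2,\qquad E=E_0-E_{ac}.
\end{equation}
It will turn out that $E\ge\mathcal H(u_0)$.

\subsubsection{Well-prepared data}
The data are well prepared if $E_0=\mathcal H(u_0)$. In this case $E_{ac}=0$. Only the leading order of the energy is prescribed, and nothing is assumed about individual lines.

\subsubsection{Ill-prepared data}
The data are ill prepared if $E_0=\mathcal H(u_0)+E_{ac}$ with $E_{ac}>0$. The sound may then carry more energy than the vortices.

\section{Main results}

The first result needs no preparation of the data.

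\begin{Theorem}\label{T1}
Let $\psi_\ep$ solve \eqref{GP}, \eqref{regime} with data satisfying \eqref{IC}. Then, along a subsequence, $Pv_\ep(t)\weak u(t)$ weakly in $L^2(\R^3)$, locally uniformly in $t\ge0$. The limit $u$ is a dissipative solution to \eqref{HVBK} with the initial value $u_0$ and the energy $E$ given by \eqref{IC2}.
\end{Theorem}

The second one identifies the limit for well- and ill-prepared data.

\begin{Theorem}\label{T2}
Assume in addition that $U$ is a regular solution on $[0,T]$ with $U(0)=u_0$. Then every limit $u$ satisfies
$$
\|u(t)-U(t)\|_2^2+\mathcal D(t)\le C\big(E-\mathcal H(u_0)\big),\qquad 0\le t\le T,
$$
with $C$ depending only on the regular solution. If the data are well or ill prepared, then for every $t\in(0,T]$ the whole family converges:
\begin{align*}
v_\ep(t)&\weak U(t)&&\mbox{weakly in }L^2(\R^3),\\
m_\ep(t)&\to U(t),\quad\curl m_\ep(t)\to\Omega(t)&&\mbox{in the sense of distributions},\\
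\T_\ep(t)&\weak U\otimes U+|\Omega|(I-\tau\otimes\tau)&&\mbox{weakly-$*$ as measures}.
\end{align*}
\end{Theorem}

System \eqref{HVBK} is quasilinear, with dispersion only along the vortex lines, so the existence of regular solutions requires a proof. Let $\Sigma=\{a\in\R^2:|a|\le1\}\times(\R/\mathbb Z)$ and let $f\ge0$ be smooth with compact support in $\{|a|<1\}$. An embedding $\gamma=\gamma(a,\sigma)$ of $\Sigma$ into $\R^3$ defines a {\it vortex bundle} $\Omega[\gamma]$ by
$$
\langle\Omega[\gamma],\varphi\rangle=\int_\Sigma f(a)\,\partial_\sigma\gamma\cdot\varphi(\gamma)\dd a\dd\sigma .
$$

\begin{Theorem}\label{T3}
For every such $f$ and every smooth embedding $\gamma_0$ there are $T>0$ and a regular solution $U$ on $[0,T]$ with $\curl U(0)=\Omega[\gamma_0]$. Moreover, there are well-prepared and ill-prepared data with $u_0=U(0)$.
\end{Theorem}

The bundle may have any shape, knot type and twist. We make no claim about the existence of regular solutions whose vortex lines are not closed.

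Section \ref{S3} compares dissipative and regular solutions. Sections \ref{S4}--\ref{S6} establish \eqref{defect} and prove Theorems \ref{T1} and \ref{T2}. Theorem \ref{T3} is proved in Section \ref{S7}.

\section{Relative energy functional and inequality}\label{S3}

The functional $|\omega|(\R^3)$ is modulated by a vector field $X$ that extends the direction of $\Omega$. This device is due to Jerrard and Smets \cite{JSm} for a single curve. Brenier and Duan \cite{BD} used an Eulerian version for the curve-shortening flow.

\begin{Lemma}\label{calib}
Let $U$ be a regular solution. There is $X\in C^3_c([0,T]\times\R^3;\R^3)$ with $|X|\le1$ and $X\cdot\Omega=|\Omega|$ such that $Y=U+\curl X$ satisfies $\pat U=P(Y\times\Omega)$ and
$$
\mathcal Q(\xi):=(\pat X+Y\cdot\nabla X)\cdot\xi-(\xi\cdot\nabla Y)\cdot(\xi-X)
$$
satisfies $|\mathcal Q(\xi)|\le C(1-X\cdot\xi)$ for all $(t,x)$ and all unit vectors $\xi$.
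\end{Lemma}

\begin{proof}
Let $Y_0=U+\curl\tau$. Since $\Omega\cdot\nabla\tau=\curl\tau\times\Omega$, equation \eqref{HVBK} reads $\pat U=P(Y_0\times\Omega)$. Hence $\pat\Omega+Y_0\cdot\nabla\Omega=\Omega\cdot\nabla Y_0$, and $\supp\Omega(t)$ is transported by $Y_0$. Put $d=\dist(x,\supp\Omega(t))$ and choose $d_0>0$ such that $|\tau|=1$ for $d<2d_0$. We have
\begin{equation}\label{taueq}
\pat\tau+Y_0\cdot\nabla\tau=(I-\tau\otimes\tau)(\tau\cdot\nabla Y_0)+O(d^2),
\end{equation}
because the error is a $C^2$ function which vanishes on the open set $\{\Omega\ne0\}$.

Take a truncated multiple of the fourth power of a regularized distance to $\supp\Omega(0)$ and transport it by $Y_0$. This gives $\vartheta\in C^3$ with $0\le\vartheta\le1$, $\pat\vartheta+Y_0\cdot\nabla\vartheta=0$, $\vartheta=1$ for $d\ge d_0$, and
$$
d^4\lesssim\vartheta,\qquad|\nabla^j\vartheta|\lesssim d^{4-j}\quad(j=0,1,2)\qquad\mbox{for }d<d_0 .
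$$
Set $X=(1-\vartheta)\tau$. Then $Y-Y_0=O(d^3)$ and $\nabla(Y-Y_0)=O(d^2)$. In particular $Y\times\Omega=Y_0\times\Omega$.

For $d\ge d_0$ we have $X=0$ and $\mathcal Q$ is bounded. For $d<d_0$ we have $1-X\cdot\xi\gtrsim d^4+|\xi-\tau|^2$. The vector $(\pat+Y\cdot\nabla)\tau$ is orthogonal to $\tau$, and $(\pat+Y\cdot\nabla)\vartheta=O(d^6)$. Thus \eqref{taueq} gives
\begin{align*}
(\pat X+Y\cdot\nabla X)\cdot\xi&=(I-\tau\otimes\tau)(\tau\cdot\nabla Y_0)\cdot(\xi-\tau)+O(d^4+|\xi-\tau|^2),\\
(\xi\cdot\nabla Y)\cdot(\xi-X)&=(\tau\cdot\nabla Y_0)\cdot(\xi-\tau)+O(d^4+|\xi-\tau|^2).
\end{align*}
We subtract and use $\tau\cdot(\xi-\tau)=-\frac12|\xi-\tau|^2$.
\end{proof}

For a dissipative solution $u$ we define the {\it relative energy}
$$
\mathcal E(t)=\frac12\|u-U\|_2^2+\int(1-X\cdot\xi)\dd|\omega_t|+\mathcal D(t)=E-\langle u,Y\rangle+\frac12\|U\|_2^2 .
$$

\begin{Proposition}\label{REI}
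We have $\mathcal E(t)\le{\rm e}^{Ct}\mathcal E(0)$ on $[0,T]$. If $u(0)=U(0)$, then $\mathcal E(0)=E-\mathcal H(u(0))$.
\end{Proposition}

\begin{proof}
The field $Y$ is admissible in \eqref{weak}, as one sees by cutting off and mollifying its vector potential. Put $z=u-U$. For solenoidal fields,
$$
\diver(U\otimes u+u\otimes U)=\nabla(U\cdot u)+\Omega\times u+\omega\times U .
$$
We use this identity, and the same one with $u$ replaced by $U$, to get
$$
\langle u\otimes u,\nabla Y\rangle=\langle z\otimes z,\nabla Y\rangle-\langle z,Y\times\Omega\rangle-\int(U\times Y)\cdot{\rm d}\omega_t .
$$
Further, $\langle u,\pat Y\rangle-\langle U,\pat U\rangle=\langle z,Y\times\Omega\rangle+\int\pat X\cdot{\rm d}\omega_t$. Since $U\times Y=Y\times\curl X$, we also have
$$
\big(\pat X-U\times Y+\nabla(X\cdot Y)\big)\cdot\xi-\xi\otimes\xi:\nabla Y=\mathcal Q(\xi),
$$
and the gradient integrates to zero against $\omega_t$. Therefore \eqref{weak} yields
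$$
\big[\mathcal E\big]_0^{t_1}=-\int_0^{t_1}\Big(\langle z\otimes z,\nabla Y\rangle+\int\mathcal Q(\xi)\dd|\omega_t|\Big)\dd t-\int_{[0,t_1]\times\R^3}\nabla Y:{\rm d}\mu_C .
$$
By Lemma \ref{calib} and \eqref{defect}, the right-hand side is at most $C\int_0^{t_1}\mathcal E\dd t$, and the Gronwall lemma applies. The second claim follows from $X\cdot\Omega=|\Omega|$.
\end{proof}

\section{Preliminary calculations}\label{S4}

Since $m-v=(|\psi|-1)v$ and $\curl m=\frac2N\nabla{\rm Re}\,\psi\times\nabla{\rm Im}\,\psi$, conservation of energy gives, uniformly in time,
\begin{equation}\label{bounds}
\|\T\|_1+\|v\|_2+\|s\|_2\lesssim1,\qquad\|\vr-1\|_2+\|m-v\|_1\lesssim\ep k,\qquad\|\curl m\|_1\lesssim k .
\end{equation}
For solenoidal $\varphi\in C_c^\infty$, the functions $t\mapsto\langle m,\varphi\rangle$ are uniformly Lipschitz by \eqref{cons}. Hence there is a subsequence, fixed from now on, along which $Pv_\ep(t)\weak u(t)$ locally uniformly in $t$. The limit is weakly continuous and $u(0)=u_0$. We may also assume that $\T_\ep\dd x\dd t$ converges weakly-$*$ to a measure $\overline\T$.

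Let $\eta\ge0$ be a standard mollifier. A subscript $\ell$ denotes convolution with $\ell^{-3}\eta(\cdot/\ell)$, and we put
$$
\ell=\ep k^6,\qquad V=v_\ell,\qquad W=PV .
$$
Then $W(t)\weak u(t)$, and $V\otimes V\le\T_\ell$ by the Jensen inequality. A solenoidal field $w$ satisfies $w(x-y)-w(x)=\curl\int_0^1y\times w(x-\lambda y)\dd\lambda$. We apply this to $w=\curl m$ and use \eqref{bounds} to obtain
\begin{equation}\label{close}
\curl(W-m-F)=0\qquad\mbox{for some $F$ with }\|F\|_1\lesssim\ep k^7 .
\end{equation}

As in \cite{BM}, the sound is described by the acoustic system
\begin{equation}\label{ac}
\Ma\,\pat S+\Delta\Phi=0,\qquad\Ma\,\pat\nabla\Phi+\nabla S=0,\qquad(S,\nabla\Phi)(0)=(s_0,Qv_0).
\end{equation}

\begin{Lemma}\label{sound}
For every $t>0$, $\nabla\Phi_\ep(t)\to0$ in $L^2_{loc}(\R^3)$. For every $t\ge0$,
\begin{equation}\label{budget}
\limsup_{\ep\to0}\Big(\int\tr(\T_\ell-V\otimes V)\dd x+\|QV-\nabla\Phi\|_2^2+\|W-u\|_2^2\Big)\le2E-\|u\|_2^2 .
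\end{equation}
\end{Lemma}

\begin{proof}
Let $(\tilde S,\nabla\tilde\Phi)$ solve the acoustic system with data whose Fourier transforms lie in $C_c^\infty(\R^3\setminus\{0\})$. The dispersive estimate for the wave equation gives $\|\nabla\tilde\Phi(t)\|_{W^{1,\infty}}\lesssim(1+t/\Ma)^{-1}$. By \eqref{cons},
$$
\frac{\rm d}{{\rm d}t}\big(\langle s,\tilde S\rangle+\langle m,\nabla\tilde\Phi\rangle\big)=\langle\T,\nabla^2\tilde\Phi\rangle+\frac12\langle s^2,\Delta\tilde\Phi\rangle-\frac{\Ma}{4N^2}\langle s,\Delta^2\tilde\Phi\rangle ,
$$
and the right-hand side tends to zero in $L^1(0,t)$. By \eqref{bounds} we may replace $m$ by $V$ in the pairing, with an error $o(1)$.

Such data are dense and the acoustic group is unitary in $L^2$. This proves the first claim, and it shows that $\langle s,S\rangle+\langle QV,\nabla\Phi\rangle\to2E_{ac}$ at every time. Consequently
$$
\|QV\|_2^2+\|s\|_2^2=2E_{ac}+\|QV-\nabla\Phi\|_2^2+\|s-S\|_2^2+o(1).
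$$
Also $\|W\|_2^2=\|u\|_2^2+\|W-u\|_2^2+o(1)$. We insert both relations into
$2E_\ep=\int\tr(\T_\ell-V\otimes V)\dd x+\|W\|_2^2+\|QV\|_2^2+\|s\|_2^2$.
\end{proof}

\section{The stress of the vortex lines}\label{S5}

In this section the time is fixed. We call a family of Borel sets $A_\ep\subset\R^3$ {\it thin} if, for every unit vector $e$ and every $R$, the measure of $\{e\cdot x:x\in A_\ep,\ |x|<R\}\subset\R$ tends to zero.

\begin{Proposition}\label{static}
The distribution $\omega=\curl u$ is a finite measure, and for every thin family
\begin{equation}\label{thin}
\liminf_{\ep\to0}\int_{\R^3\setminus A_\ep}|W-u|^2\dd x\ge2|\omega|(\R^3).
\end{equation}
If $(W-u)\otimes(W-u)\weak\mathbb S$ as measures along a subsequence, then $\tr\mathbb S\ge2|\omega|$ and
\begin{equation}\label{linear}
\big|\mathbb S-(I-\xi\otimes\xi)|\omega|\big|\le c\,(\tr\mathbb S-2|\omega|).
\end{equation}
\end{Proposition}

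Jerrard and Seis \cite{JSe} proved an estimate of the type \eqref{linear} for an incompressible field whose vorticity is assumed to be close to one curve with some regularity. Here the number of lines is unbounded and their geometry is unknown, so we argue by slicing.

\subsection{A directional lower bound in the plane}

Let $\hat Z$ be the unitary Fourier transform of $Z\in L^2(\R^2;\R^2)$. For a unit vector $e\in\R^2$ put
$$
I_e(Z)=\int_{\R^2}(e\cdot n)^2|n^\perp\cdot\hat Z(\kappa)|^2\dd\kappa,\qquad n=\kappa/|\kappa| .
$$
Then $I_{e_1}(Z)+I_{e_2}(Z)\le\|Z\|_2^2$. Fix a radial $g\in C_c^\infty(B_1)$ with $\int g=1$ and set $G_r(x)=(\partial_eg)(x/r)/(r\sqrt{4\pi}\|\partial_eg\|_2)$. By the Plancherel theorem,
$$
I_e(Z)=\int_0^\infty\|G_r*\curl Z\|_2^2\,\frac{{\rm d}r}r,\qquad\|G_r\|_2^2=\frac1{4\pi},\qquad\|G_r\|_1\lesssim r,\qquad\|\nabla G_r\|_2\lesssim\frac1r .
$$
Let $I_e^\ep(Z)$ be the same integral over $r<k^{-3}$, and put $\Lambda=\log k$.

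We use the ball construction of Jerrard and Sandier in the form \cite[Theorem 4.1]{SS}. Let $O\subset\R^2$ be open, let $\delta$ be smaller than an absolute constant, and let $\psi$ be smooth with
$$
\mathcal F:=\int_O\Big[\frac12|\nabla\psi|^2+\frac{(|\psi|^2-1)^2}{4\delta^2}\Big]\dd x\le\delta^{-1/2}.
$$
Put $O_\delta=\{x\in O:\dist(x,\partial O)>\delta\}$. Then $\{x\in O_\delta:|\psi|\le\frac12\}$ is covered by finitely many disjoint closed discs of total radius $\frac12$, and the degrees $d_i$ of $\psi$ around the discs contained in $O_\delta$ satisfy $\sum|d_i|\le c\mathcal F/|\log\delta|$.

\begin{Lemma}\label{planar}
Fix $R>0$ and $\beta\in(0,1)$. Let $\phi\in C^1_c(B_R)$ with $\|\phi\|_{C^1}\le R$. Let $\psi\in H^1(B_{R+2})$, $m={\rm Im}(\overline\psi\nabla\psi)/N$, and assume that $\curl(Z-m-F)=0$ in $B_{R+2}\subset\R^2$, where
$$
\int_{B_{R+2}}\Big[\frac12|\nabla\psi|^2+\frac{(|\psi|^2-1)^2}{4\ep^2}\Big]\dd x\le k^2\Lambda,\qquad\|Z\|_2^2\le\Lambda,\qquad\|F\|_1\le\ep k^8 .
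$$
Then $I_e^\ep(\phi Z)\ge\beta|\langle\curl Z,\phi^2\rangle|-o(1)$, where $o(1)$ depends only on $\ep$, $R$ and $\beta$.
\end{Lemma}

\begin{proof}
{\it Step 1: point vortices.} By density we may assume that $\psi$ is smooth, at the cost of doubling the bounds. Fix $\alpha\in(\beta,1)$ and apply the ball construction to $\psi(\ep^\alpha\cdot)$ with $\delta=\ep^{1-\alpha}$. In the original variables the discs have total radius at most $\ep^\alpha$, and $\sum|d_i|\lesssim k\Lambda$. Let $a_i$ be the centers of the discs with $d_i\neq0$.

Put $\tilde\psi=\psi/\max\{|\psi|,\frac12\}$. The currents of $\psi$ and $\tilde\psi$ differ by at most $c\,||\psi|^2-1||\nabla\psi|$, hence by $O(\ep k^2\Lambda)$ in $L^1$. In $B_{R+1}$, the curl of the current of $\tilde\psi$ vanishes outside the discs, has integral $2\pi d_i$ over each disc, and has $L^1$ norm $O(k^2\Lambda)$. Therefore
\begin{equation}\label{jac}
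\Big|\langle\curl Z,\zeta\rangle-\frac{2\pi}N\sum_id_i\zeta(a_i)\Big|\lesssim\ep^\alpha k^2\|\nabla\zeta\|_\infty,\qquad\zeta\in C^1_c(B_R).
\end{equation}

{\it Step 2: good scales.} Take a minimal spanning tree of the points $a_i$. It has $O(k\Lambda)$ edges. Let $p(r)$ be the number of edges with length in $[k^{-3}r,2r)$, so that $\int_0^\infty p(r)\dd r/r\lesssim k\Lambda^2$. Call $r\in[\ep^\beta,k^{-3}]$ good if $p(r)\le\Lambda^3$. The good scales have ${\rm d}r/r$-measure $k(\beta-O(1/\Lambda))$.

Fix a good $r$. The edges shorter than $2r$ divide the points into clusters $\mathcal C$. Since the tree is minimal, distinct clusters are at distance at least $2r$. Each cluster has diameter $O(\Lambda^3r)$. All but at most $\Lambda^3$ of them contain only edges shorter than $k^{-3}r$. We call these tight; they have diameter $O(\Lambda k^{-2}r)$.

Choose $a_{\mathcal C}\in\mathcal C$ and let $d_{\mathcal C}$ be the total degree of $\mathcal C$. Put $\nu_{\mathcal C}=d_{\mathcal C}\delta_{a_{\mathcal C}}$ if $\mathcal C$ is tight, and $\nu_{\mathcal C}=\sum_{a_i\in\mathcal C}d_i\delta_{a_i}$ otherwise. Then
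\begin{equation}\label{approx}
\Big\|G_r*\Big(\curl(\phi Z)-\frac{2\pi}N\sum_{\mathcal C}\phi(a_{\mathcal C})\nu_{\mathcal C}\Big)\Big\|_2\lesssim r\Lambda^{1/2}+\frac{\ep^\alpha k^2}r+\Lambda^4r+\frac{\Lambda^2}{k^2}\lesssim k^{-3/2}.
\end{equation}
The four errors come from the term $\nabla^\perp\phi\cdot Z$, from \eqref{jac}, from freezing $\phi$ on each cluster, and from collapsing the tight clusters.

{\it Step 3: the energy of a cluster.} The functions $G_r*\nu_{\mathcal C}$ have disjoint supports. For a tight cluster,
$\|G_r*\nu_{\mathcal C}\|_2^2=d_{\mathcal C}^2/(4\pi)\ge|d_{\mathcal C}|/(4\pi)$. For any cluster, $\int e\cdot(x-a_{\mathcal C})\,G_r*\nu_{\mathcal C}\dd x$ is a fixed nonzero multiple of $r^2d_{\mathcal C}$, and the integrand is supported within distance $O(\Lambda^3r)$ of $a_{\mathcal C}$. By the Cauchy--Schwarz inequality,
$$
\|G_r*\nu_{\mathcal C}\|_2^2\ge\frac{d_{\mathcal C}^2}{C\Lambda^{12}}\ge\frac{|d_{\mathcal C}|}{4\pi}-C\Lambda^{12}.
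$$
We sum over the clusters and use $\pi/N^2=k^{-1}(2\pi/N)$ and \eqref{jac} with $\zeta=\phi^2$. This gives
$$
\Big\|\frac{2\pi}N\sum_{\mathcal C}\phi(a_{\mathcal C})\,G_r*\nu_{\mathcal C}\Big\|_2^2\ge\frac1k\Big(|\langle\curl Z,\phi^2\rangle|-\frac{C\Lambda^{15}}k\Big).
$$
Finally we integrate over the good scales. By \eqref{approx} and the bounds $I_e(\phi Z)\lesssim\Lambda$ and $|\langle\curl Z,\phi^2\rangle|\lesssim\Lambda^{1/2}$, all errors are $o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{static}}

{\it Step 1: slices.} Fix $\phi\in C_c^\infty(\R^3)$ and a positively oriented orthonormal basis $e_1,e_2,e_3$. A prime denotes the first two components of a vector. We claim that, for any sets $J_\ep\subset\R$ with $|J_\ep|\to0$,
\begin{equation}\label{slice}
\liminf_{\ep\to0}\int_{\R\setminus J_\ep}I_e\big(\phi(W-u)'(\cdot,x_3)\big)\dd x_3\ge|\langle\omega_3,\phi^2\rangle| .
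\end{equation}
By \eqref{close}, the Fubini theorem and the Chebyshev inequality, Lemma \ref{planar} applies to $Z=W'(\cdot,x_3)$ for $x_3$ outside a set of measure $O(1/\Lambda)$. We add this set to $J_\ep$. The functions $x_3\mapsto\langle\curl Z,\phi^2\rangle$ are bounded in $L^2(\R)$, and their integrals tend to $\langle\omega_3,\phi^2\rangle$. As $\beta<1$ is arbitrary, \eqref{slice} holds with the integrand $I_e^\ep(\phi W')$. Now $\int I_e^\ep(\phi u')\dd x_3\to0$ by dominated convergence, and $I_e^\ep\le I_e$. This proves \eqref{slice}.

Let $\lambda$ be a weak-$*$ limit of $1_{\R^3\setminus A_\ep}|W-u|^2\dd x$. Summing \eqref{slice} over $e=e_1,e_2$, we get $\int\phi^2\dd\lambda\ge2|\langle e_3\cdot\omega,\phi^2\rangle|$. Every nonnegative test function is a limit of squares of test functions, and $e_3$ is arbitrary. Hence $\omega$ is a measure and $\lambda\ge2|\omega|$. This gives \eqref{thin} and, for $A_\ep=\emptyset$, the inequality $\tr\mathbb S\ge2|\omega|$.

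{\it Step 2: sheared slices.} Let $h(\kappa)$ be the three-dimensional Fourier transform of $\phi(W-u)$, and put
$$
M=\int\phi^2\dd|\omega|,\qquad\mathfrak e=\int\phi^2\dd(\tr\mathbb S-2|\omega|)+\int\phi^2|\xi-e_3|\dd|\omega| .
$$
In the rest of the proof, relations between integrals hold up to $o(1)$ and all constants are absolute. We have $\int|h|^2\le2M+\mathfrak e$.

The proof of \eqref{slice} used only the energy bound, \eqref{close} and $W\weak u$. These properties survive if we pull back $\psi$, and the vector fields as one-forms, by a shear $x\mapsto x+(b\cdot x')e_3$ with $b\in\R^2$. For $b\in\{0,\pm e_1,\pm e_2\}$ we thus obtain
\begin{equation}\label{shear}
\int(e\cdot n_b)^2|n_b^\perp\cdot h_b|^2\dd\kappa\ge\Big|\int\phi^2(e_3-b)\cdot{\rm d}\omega\Big|\ge M-2\mathfrak e,
\end{equation}
where $n_b=(\kappa'+\kappa_3b)/|\kappa'+\kappa_3b|$ and $h_b=h'+h_3b$.

Write $n=n_0$ and $h'=an^\perp+qn$. The case $b=0$ of \eqref{shear} says that $\int|a|^2n\otimes n\ge(M-2\mathfrak e)I_2$. Comparing with $\int|h|^2$, we find
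\begin{equation}\label{alg1}
\int(|q|^2+|h_3|^2)\le c\mathfrak e,\qquad\int|a|^2n^\perp\otimes n^\perp=MI_2+O(\mathfrak e).
\end{equation}
For $b=\pm e_i$ we have
$$
|n_b^\perp\cdot h_b|^2+|n_b\cdot h_b|^2=|h|^2\pm2{\rm Re}(h_i\overline{h_3}),
$$
and the integral of the first term is at least $2M-4\mathfrak e$. Using both signs, we get
\begin{equation}\label{alg2}
\Big|{\rm Re}\int h_i\overline{h_3}\Big|\le c\mathfrak e,\qquad\int|n_b\cdot h_b|^2\le c\mathfrak e .
\end{equation}
Now $n_b\cdot h_b=a\,n_b\cdot n^\perp+O(|q|+|h_3|)$ and $|n_b\cdot n^\perp|\ge|\kappa_3||b\cdot n^\perp|/(2|\kappa|)$. Summing over $b=e_1,e_2$, we conclude that
\begin{equation}\label{alg3}
\int|a|^2\frac{\kappa_3^2}{|\kappa|^2}\le c\mathfrak e .
\end{equation}

{\it Step 3: incompressibility.} So far $\int|a||q|$ is only known to be of order $(M\mathfrak e)^{1/2}+\mathfrak e$. Since $\diver(W-u)=0$, the function $\kappa\cdot h$ is bounded in $L^2$. Since $W\weak u$, we have $h\to0$ in $L^2_{loc}$. Thus $\kappa\cdot h/|\kappa|\to0$ in $L^2$. From $|\kappa'|q=\kappa\cdot h-\kappa_3h_3$ we get
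$$
|a||q|\le|a|\frac{|\kappa\cdot h|}{|\kappa|}+|a|\frac{|\kappa_3|}{|\kappa|}(|h_3|+|q|).
$$
Hence $\int|a||q|\le c\mathfrak e$ by \eqref{alg1} and \eqref{alg3}. Together with \eqref{alg1} and \eqref{alg2}, this shows that
$$
\int\phi^2\dd\mathbb S=\lim{\rm Re}\int h\otimes\overline h=M(I-e_3\otimes e_3)+O(\mathfrak e).
$$
As $\phi$ is arbitrary, the inequality
$$
\big|\mathbb S-(I-e_3\otimes e_3)|\omega|\big|\le c(\tr\mathbb S-2|\omega|)+c|\xi-e_3||\omega|
$$
holds between measures. We pass to densities with respect to $\tr\mathbb S$ and, at almost every $x$, let $e_3\to\xi(x)$ within a countable dense set. This proves \eqref{linear}. \qed

\section{Interaction with sound and the limit passage}\label{S6}

Fix a symmetric $B\in C_c^\infty(\R^3;\R^{3\times3})$. Up to $o(1)$,
\begin{equation}\label{split}
\langle\T,B\rangle=\langle\T_\ell-V\otimes V,B\rangle+\langle BW,W\rangle+\langle BQV,QV\rangle+2\langle BW,QV\rangle .
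\end{equation}
The previous sections control the first three terms. At a fixed time they bound the last one only by $\mathcal D^{1/2}$, which is useless in the Gronwall argument. We show that its large part oscillates in time. For planar point vortices, time averaging of the continuity equation goes back to \cite{CJ,LX}. Our lines may move rapidly on small scales, so we use a test function built from the solution itself.

\subsection{The oscillating part}

Let $[y]_\lambda=\max\{-\lambda,\min\{y,\lambda\}\}$ and $\mathcal K=\Delta^{-1}\diver$. Define
$$
\chi=\mathcal K(BW),\qquad\zeta=\mathcal K(BPm_\ell),\qquad\theta=\zeta-\chi,\qquad\mathcal A_\ep(t)=\langle\nabla[\zeta]_k,V\rangle .
$$
Then $\nabla\chi=Q(BW)$, so that $\langle BW,QV\rangle=\langle\nabla\chi,V\rangle$.

Let $p=k/(k-1)$. The Calder\'on--Zygmund operators $P$ and $Q$ have norm $O(k)$ on $L^p$. Since $\ell^{-3/k}\le{\rm e}^3$, we have $\|\nabla^jPg_\ell\|_p\lesssim k\ell^{-j}\|g\|_1$. The kernel of $\mathcal K$ lies in $L^1+L^2$. Hence $\|\mathcal Kg\|_{L^p+L^2}\lesssim\|g\|_p$ and $\|\mathcal Kg\|_2\lesssim\|g\|_2$ for $g$ supported in $\supp B$. By \eqref{bounds}, $BP(m-v)_\ell=O(k^{-4})$ in $W^{1,p}$. Consequently, uniformly in time and for every $R$,
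\begin{equation}\label{chitheta}
\|\chi\|_{H^1}+\ell\|\nabla^2\chi\|_2\lesssim1,\qquad\|\Delta\theta\|_1+\|\theta\|_{L^p+L^2}\lesssim k^{-4},\qquad\|\theta\|_{W^{2,1}(B_R)}\lesssim k^{-3}.
\end{equation}

\begin{Lemma}\label{average}
For every bounded interval $J\subset[0,\infty)$, $\int_J\mathcal A_\ep\dd t\to0$.
\end{Lemma}

\begin{proof}
By \eqref{cons}, $\pat Pm_\ell=-\sum_j\partial_jZ_j$, where $Z_j=P(\T e_j)_\ell$ and $\|Z_j\|_p\lesssim k$. Writing $B\partial_jZ_j=\partial_j(BZ_j)-(\partial_jB)Z_j$, we obtain
$$
\|\pat\zeta\|_{L^p+L^2}\lesssim k^2,\qquad\|\zeta\|_{L^p+L^2}\lesssim1 .
$$
Let $\delta=k^{-3}$, $\Theta=[\vr_\ell-1]_\delta$ and $O=\{|\vr_\ell-1|\ge\delta\}$. By \eqref{bounds}, $\|\Theta\|_2+\|\Theta\|_k\lesssim\delta$ and $|O|^{1/2}\lesssim\ep k^4$.

For fixed $\ep$, both $\zeta$ and $\vr_\ell-1$ are Lipschitz in time with values in $L^2$, so the chain rule applies to their truncations. The continuity equation gives
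$$
\diver V=-\pat\Theta+\mathcal R,\qquad\mathcal R=1_O\diver V-1_{\R^3\setminus O}\diver(m-v)_\ell ,
$$
where $\|\mathcal R\|_1\lesssim\ep k^4/\ell=k^{-2}$. Therefore
$$
\int_J\mathcal A_\ep\dd t=\int_J\langle[\zeta]_k,\pat\Theta\rangle\dd t+O(k^{-1}).
$$
We integrate by parts in time. Since $k$ is the exponent dual to $p$, the last integral is $O(k^2\delta)=O(k^{-1})$.
\end{proof}

The next lemma combines the logarithmic inequality of Brezis and Gallou\"et \cite{BrGa} with the truncation estimate of Boccardo and Gallou\"et \cite{BoGa}.

\begin{Lemma}\label{remainder}
The field $G=\nabla\chi-\nabla[\zeta]_k$ is bounded in $L^2$, uniformly in time. At every fixed time there is a thin family $A_\ep$ such that
$$
\|G\|_2\le\|B\|_\infty\|W-u\|_{L^2(A_\ep)}+o(1).
$$
\end{Lemma}

\begin{proof}
Let $A_\ep=\{|\chi|\ge k-1\}\cup\{|\theta|\ge1\}$. On a plane, the Cauchy--Schwarz inequality in Fourier variables gives
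$$
\|\chi\|_{L^\infty(\R^2)}^2\lesssim k\big(\|\chi\|_{H^1(\R^2)}^2+\ell^2\|\nabla^2\chi\|_{L^2(\R^2)}^2\big),
$$
and $W^{2,1}(\R^2)\subset L^\infty(\R^2)$. By \eqref{chitheta} and the Chebyshev inequality, the planes of a given direction that meet $A_\ep\cap B_R$ form a set of measure $O(1/k)$. Thus $A_\ep$ is thin.

Since $|\nabla[\zeta]_k|^2=\nabla[\zeta]_k\cdot\nabla\zeta$, we have
$$
\langle\nabla[\zeta]_k,G\rangle=-\langle\nabla[\zeta]_k,\nabla\theta\rangle=\langle[\zeta]_k,\Delta\theta\rangle=O(k^{-3}).
$$
As $G$ is a gradient, it follows that
$$
\|G\|_2^2=\langle\nabla\chi,G\rangle+O(k^{-3})=\langle BW,G\rangle+O(k^{-3}).
$$
In particular $G$ is bounded. Outside $A_\ep$ we have $G=-\nabla\theta$, and
$$
\int_{\{|\theta|<1\}}|\nabla\theta|^2\dd x=-\langle[\theta]_1,\Delta\theta\rangle\to0 .
$$
Hence $\|G\|_2^2\le\|BW\|_{L^2(A_\ep)}\|G\|_2+o(1)$. Finally $\|Bu\|_{L^2(A_\ep)}\to0$, because $|A_\ep\cap\supp B|\to0$.
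\end{proof}

\subsection{General data: proof of Theorem \ref{T1}}

By \eqref{budget} and \eqref{thin}, $\mathcal D(t)=E-\mathcal H(u(t))$ is nonnegative for every $t\ge0$. The same two relations show that each of the quantities
\begin{equation}\label{four}
\int\tr(\T_\ell-V\otimes V)\dd x,\quad\|QV-\nabla\Phi\|_2^2,\quad\|W-u\|_2^2-2|\omega_t|(\R^3),\quad\|W-u\|_{L^2(A_\ep)}^2
\end{equation}
has upper limit at most $2\mathcal D(t)$.

Fix $t>0$ and write
$$
\langle BW,QV\rangle=\mathcal A_\ep+\langle G,QV-\nabla\Phi\rangle+\langle G,\nabla\Phi\rangle .
$$
The fields $BW$ and $BPm_\ell$ are bounded in $L^1$ and have fixed compact support, so $|G|\lesssim|x|^{-3}$ outside a fixed ball. Since $\nabla\Phi\to0$ in $L^2_{loc}$, the last term tends to zero. For the same reason we may replace $QV$ by $QV-\nabla\Phi$ in the third term of \eqref{split}. Now \eqref{split}, \eqref{four}, Lemma \ref{remainder} and \eqref{linear}, applied along further subsequences, give
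\begin{equation}\label{key}
\limsup_{\ep\to0}\Big|\langle\T,B\rangle-\langle Bu,u\rangle-\int B:(I-\xi\otimes\xi)\dd|\omega_t|-2\mathcal A_\ep(t)\Big|\le c\|B\|_\infty\mathcal D(t).
\end{equation}

Define $\mu_C=\overline\T-u\otimes u\dd x\dd t-(I-\xi\otimes\xi)|\omega_t|\dd t$. All terms in \eqref{key} are bounded uniformly in $t$ and $\ep$. The Fatou lemma and Lemma \ref{average} therefore yield
$$
\Big|\int_{J\times\R^3}B:{\rm d}\mu_C\Big|\le c\|B\|_\infty\int_J\mathcal D\dd t .
$$
Approximating continuous test functions by ones that are piecewise constant in time, we obtain \eqref{defect}. Finally, we test \eqref{cons}$_2$ with a solenoidal $\varphi$ and let $\ep\to0$. Since $I:\nabla\varphi=0$, this gives \eqref{weak}. \qed

\subsection{Well- and ill-prepared data: proof of Theorem \ref{T2}}

The estimate follows from Proposition \ref{REI}. For well- or ill-prepared data $E=\mathcal H(u_0)$, so $u=U$ and $\mathcal D=0$ on $[0,T]$, whichever subsequence was chosen. For $t\in(0,T]$, \eqref{four} and Lemma \ref{sound} give $QV\to0$ in $L^2_{loc}$. Hence $V\weak U$ and $v\weak U$, and the convergence of $m$ follows from \eqref{bounds}. In \eqref{split} all terms but the second tend to zero, and the limit of the second is given by \eqref{linear}. \qed

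\section{Vortex bundles: proof of Theorem \ref{T3}}\label{S7}

\subsection{Regular solutions}

We parametrize every line at constant speed, $\partial_\sigma\gamma=L\tau$ with $L=L(t,a)$ and $|\tau|=1$. Our aim is to solve
\begin{equation}\label{lag}
\pat\gamma=L^{-1}\tau\times\partial_\sigma\tau+(F+w\,\partial_\sigma\gamma),\qquad F=F[\gamma]=(K*\Omega[\gamma])\circ\gamma .
\end{equation}
The tangential term keeps the speed constant along each line:
\begin{equation}\label{gauge}
\pat L=\int_0^1\tau\cdot\partial_\sigma F\dd\sigma,\qquad L\,\partial_\sigma w=\pat L-\tau\cdot\partial_\sigma F,\qquad w|_{\sigma=0}=0 .
\end{equation}

The dispersion coefficient depends on $a$ through $L$. For this reason we give $\partial_\sigma$ the weight one and $\partial_{a_i}$ the weight two. Let $\|\cdot\|_{(n)}^2$ be the sum of the squared $L^2(\Sigma)$ norms of all derivatives of weight at most $n$. Fix an even $n\ge20$. This norm bounds the derivatives of weight at most $n-4$ in $L^\infty$. Hence we have the following {\it product rule}: a product of derivatives, each of weight at most $n$ and of total weight at most $n+2$, is controlled in $L^2$. Put $\varkappa=\sup|z-z'|/|\gamma(z)-\gamma(z')|$, where $|z-z'|$ is the distance in $\Sigma$. Note that $L\ge1/\varkappa$.

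\begin{Lemma}\label{BS}
For smooth embeddings, $\|F[\gamma]\|_{(n+1)}\le C(\|\gamma\|_{(n+1)},\varkappa)$.
\end{Lemma}

\begin{proof}
Write $\delta h=h(z)-h(z')$, so that $F(z)=\int K(\delta\gamma)(f\partial_\sigma\gamma)(z')\dd z'$. We substitute $z'=z-y$ and differentiate. A derivative of $F$ of weight at most $n+1$ is a sum of terms
$$
\int D^jK(\delta\gamma)[\delta h_1,\dots,\delta h_j]\,(\partial^\beta f\,\partial_\sigma h_0)(z')\dd z',
$$
where $h_0,\dots,h_j$ are derivatives of $\gamma$ of total weight at most $n+1$. Let $h$ be one of the largest weight. The others are controlled in $C^3$. If $h=h_0$, we write $\partial_\sigma h(z')=-\partial_{\sigma'}\delta h$ and integrate by parts. In all cases the term takes the form $\int H(z,z')\,\delta h\dd z'$ with
$$
H(z,z-y)=H_0(z,y)+O(|y|^{-2}).
$$
Here $H_0$ is smooth and homogeneous of degree $-3$ in $y\ne0$, with bounds uniform in $z$, and it vanishes for $z$ near $\partial\Sigma$.

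Moreover, $H_0$ is a sum of $y$-derivatives of functions homogeneous of degree $-2$. This is clear if $h=h_0$. Otherwise $H_0$ is obtained by differentiating $(DK)(Ay)=\nabla_y[K(Ay)]A^{-1}$ with respect to the matrix $A$ at $A=\nabla\gamma(z)$. So $H_0$ has zero mean on spheres, and by \cite{CZ} such a variable kernel defines a bounded singular integral on $L^2$. The remainder has an integrable kernel. The term is thus bounded in $L^2$ by $C\|h\|_2$.
\end{proof}

Following \cite{DW}, we use the covariant derivatives $D_i=(I-\tau\otimes\tau)\partial_i$. For a nonempty word $\mathcal I=(i_1,\dots,i_j)$ in the variables $a_1,a_2,\sigma$, put $\tau_{\mathcal I}=D_{i_1}\cdots D_{i_{j-1}}\partial_{i_j}\tau$. With $\overline\gamma=\int_0^1\gamma\dd\sigma$, define
$$
\mathcal N=\|L\|_{(n)}^2+\|\overline\gamma\|_{(n)}^2+\sum_{{\rm weight}(\mathcal I)\le n}\|\tau_{\mathcal I}\|_2^2 .
$$
The inequality $|\partial_i|\tau_{\mathcal I}||\le|D_i\tau_{\mathcal I}|$ and the Sobolev embedding bound $\tau_{\mathcal I}$ in $L^\infty$ for weights up to $n-4$. Ordinary derivatives of $\tau$ are polynomials in $\tau$ and the $\tau_{\mathcal I}$ of the same total weight, and conversely. So $\mathcal N$ controls $\|\tau\|_{(n)}$. Derivatives in $a$ alone have even weight, so by the Poincar\'e inequality in $\sigma$, $\mathcal N$ also controls $\|\gamma\|_{(n+1)}$. We claim that each of the two terms in \eqref{lag}, taken alone, generates a smooth evolution with
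\begin{equation}\label{apriori}
\frac{{\rm d}\mathcal N}{{\rm d}t}+\|\pat\gamma\|_{(n-1)}\le C(\mathcal N,\varkappa).
\end{equation}

{\it The binormal flow.} By the transformation of Hasimoto \cite{Ha}, the equation $\pat\gamma=L^{-1}\tau\times\partial_\sigma\tau$ reduces for each $a$ to the one-dimensional cubic Schr\"odinger equation. A Galilean transformation makes the boundary condition periodic. The solution is therefore global, smooth and smoothly dependent on $a$. We have $\pat L=0$ and $\pat\tau=L^{-2}\tau\times D_\sigma\partial_\sigma\tau$. The $D_i$, including $D_t$, commute with $\tau\times$, and
$$
D_i\partial_j\tau=D_j\partial_i\tau,\qquad[D_i,D_j]Z=(\partial_j\tau\cdot Z)\partial_i\tau-(\partial_i\tau\cdot Z)\partial_j\tau\quad\mbox{for }Z\perp\tau .
$$
Hence $D_t\tau_{\mathcal I}-L^{-2}\tau\times D_\sigma^2\tau_{\mathcal I}$ is a sum of products of total weight at most $n+2$. Each product contains an $a$-derivative of $L$ or at least three differentiated factors $\tau$. So every factor has weight at most $n$, and the product rule applies. The principal term does not contribute, since $\int_0^1Z\cdot(\tau\times D_\sigma^2Z)\dd\sigma=0$. Finally, $\pat\overline\gamma=L^{-1}\int_0^1\tau\times\partial_\sigma\tau\dd\sigma$ is controlled in $\|\cdot\|_{(n)}$ after one integration by parts in the top-order term. This proves \eqref{apriori}.

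{\it The Euler flow.} To solve $\pat\gamma=F+w\partial_\sigma\gamma$, take the classical solution of the incompressible Euler system with initial vorticity $\Omega[\gamma]$, carry the lines along, and reparametrize them. The Euler solution stays smooth as long as its vorticity is bounded \cite{BKM}, hence as long as $\mathcal N$ and $\varkappa$ are bounded. By Lemma \ref{BS} and \eqref{gauge}, the functions
$$
\pat L,\qquad w,\qquad\pat\overline\gamma,\qquad(\pat-w\partial_\sigma)\tau=L^{-1}(I-\tau\otimes\tau)\partial_\sigma F
$$
are controlled in $\|\cdot\|_{(n)}$. By the product rule, $(\pat-w\partial_\sigma)\tau_{\mathcal I}$ is controlled in $L^2$. Since $\partial_\sigma w$ is bounded, \eqref{apriori} follows.

We now run the two evolutions alternately, each at double speed, on time intervals of length $1/j$. By \eqref{apriori}, which also bounds the Lipschitz constant of $\pat\gamma$, the quantities $\mathcal N$ and $\varkappa$ stay bounded on an interval $[0,T]$ independent of $j$. A subsequence converges in $C([0,T];C^{n/2-3}(\Sigma))$. The two switching functions, which take the values $0$ and $2$, converge weakly-$*$ to $1$. So the limit is a family of embeddings solving \eqref{lag}. By the equation, it has any prescribed finite smoothness in $(t,a,\sigma)$ if $n$ is large.

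Put $\Omega=\Omega[\gamma]$ and $U=K*\Omega$. Regard $\tau$ as a field on $\gamma(t,\Sigma)$ and cut it off away from $\supp\Omega$. By \eqref{lag}, $\Omega$ is transported by $U+\tau\times(\tau\cdot\nabla\tau)$, that is,
$$
\pat\Omega=\curl(U\times\Omega+\Omega\cdot\nabla\tau).
$$
This is \eqref{HVBK}, and $U$ is a regular solution.

\subsection{Initial data}

Let $\Omega_0=\Omega[\gamma_0]$ and $U_0=K*\Omega_0$. Since $f$ is bounded, there are $O(k)$ points $a_i\in\supp f$, at mutual distances $\gtrsim k^{-1/2}$, such that $\frac{2\pi}N\sum\delta_{a_i}\weak f\dd a$. Let $h_i$ be the Biot--Savart field of the curve $\gamma_0(a_i,\cdot)$ with circulation $2\pi$, and let $r_i$ be the distance to this curve. Off the curves, $h=\sum h_i$ is the gradient of a phase $\varphi$ defined modulo $2\pi$. We set
$$
\psi_{0,\ep}=\min\{1,\min_ir_i/\ep\}\,{\rm e}^{{\rm i}\varphi}.
$$
Then $v_\ep(0)=|\psi_{0,\ep}|h/N$ and $E_\ep(\psi_{0,\ep})=\frac12\|v_\ep(0)\|_2^2+O(1/k)$.

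Fix a small $\delta>0$ and split $K=K^\flat+K^\sharp$ by a smooth cut-off, with $K^\flat$ supported in $B_\delta$. Split $h_i$ and $h$ accordingly. Then $h^\sharp/N\to K^\sharp*\Omega_0=U_0+O(\delta)$ in $L^2\cap L^\infty$.

To estimate $h_i^\flat(x)$, let $y(\lambda)$ be the arclength parametrization of the curve, starting from the point nearest to $x$. On the relevant arc, $|x-y|^2\ge(1-C\delta)(r_i^2+\lambda^2)$ and $|y'\times(x-y)|\le r_i+C\lambda^2$. Integration gives $|h_i^\flat|\le(1+C\delta)r_i^{-1}1_{\{r_i\le\delta\}}$. Therefore $\|h^\flat\|_1/N\lesssim\delta$ and
\begin{align*}
\frac1{N^2}\sum_i\int|\psi_{0,\ep}|^2|h_i^\flat|^2\dd x&\le(1+C\delta)\frac{2\pi(k+C)}{N^2}\sum_iL(0,a_i)\to2(1+C\delta)\|\Omega_0\|_1,\\
\frac1{N^2}\sum_{i\ne j}\int|h_i^\flat||h_j^\flat|\dd x&\lesssim\frac1{N^2}\sum_{i\ne j}\log^+\frac{C\delta}{|a_i-a_j|}\lesssim\delta^2 .
\end{align*}
We let $\ep\to0$ and then $\delta\to0$. This gives $v_\ep(0)\weak U_0$ and $\limsup E_\ep(\psi_{0,\ep})\le\mathcal H(U_0)$. The opposite inequality is $\mathcal D(0)\ge0$ in Theorem \ref{T1}. So these data are well prepared.

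Finally, let $s_0,\Phi_0\in C_c^\infty(\R^3)$, not both zero, and multiply $\psi_{0,\ep}$ by $(1+\Ma\,s_0)^{1/2}{\rm e}^{{\rm i}N\Phi_0}$. Then $v_\ep(0)\weak U_0+\nabla\Phi_0$ and $s_\ep(0)\weak s_0$. Since $\langle U_0,\nabla\Phi_0\rangle=0$, the limit energy increases by exactly $E_{ac}$. The new data are ill prepared. \qed

\begin{thebibliography}{99}
\bibitem{BJOS} S. Baldo, R. L. Jerrard, G. Orlandi, H. M. Soner, Convergence of Ginzburg--Landau functionals in three-dimensional superconductivity, {\it Arch. Ration. Mech. Anal.} 205 (2012).
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, {\it Comm. Math. Phys.} 94 (1984).
\bibitem{BK} I. L. Bekarevich, I. M. Khalatnikov, Phenomenological derivation of the equations of vortex motion in He II, {\it Soviet Phys. JETP} 13 (1961).
\bibitem{BoGa} L. Boccardo, T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, {\it J. Funct. Anal.} 87 (1989).
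\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi, Weak-strong uniqueness for measure-valued solutions, {\it Comm. Math. Phys.} 305 (2011).
\bibitem{BD} Y. Brenier, X. Duan, From conservative to dissipative systems through quadratic change of time, with application to the curve-shortening flow, {\it Arch. Ration. Mech. Anal.} 227 (2018).
\bibitem{BF} J. B\v rezina, E. Feireisl, Measure-valued solutions to the complete Euler system, {\it J. Math. Soc. Japan} 70 (2018).
\bibitem{BM} J. B\v rezina, V. M\'acha, Low stratification of the complete Euler system, arXiv:1812.08465.
\bibitem{BrGa} H. Brezis, T. Gallou\"et, Nonlinear Schr\"odinger evolution equations, {\it Nonlinear Anal.} 4 (1980).
\bibitem{CZ} A. P. Calder\'on, A. Zygmund, On singular integrals, {\it Amer. J. Math.} 78 (1956).
\bibitem{CJ} J. E. Colliander, R. L. Jerrard, Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation, {\it Int. Math. Res. Not.} (1998).
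\bibitem{PJMW} M. del Pino, R. Juneman, M. Musso, J. Wei, On the vortex filament conjecture for the Gross--Pitaevskii equation, arXiv:2609.13078.
\bibitem{DW} W. Ding, Y. Wang, Local Schr\"odinger flow into K\"ahler manifolds, {\it Sci. China Ser. A} 44 (2001).
\bibitem{FKM} E. Feireisl, C. Klingenberg, S. Markfelder, On the low Mach number limit for the compressible Euler system, arXiv:1804.09509.
\bibitem{Ge} P. G\'erard, The Cauchy problem for the Gross--Pitaevskii equation, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006).
\bibitem{HV} H. E. Hall, W. F. Vinen, The rotation of liquid helium II. II, {\it Proc. Roy. Soc. London Ser. A} 238 (1956).
\bibitem{Ha} H. Hasimoto, A soliton on a vortex filament, {\it J. Fluid Mech.} 51 (1972).
\bibitem{Ho} D. D. Holm, Introduction to HVBK dynamics, in {\it Quantized Vortex Dynamics and Superfluid Turbulence}, Lecture Notes in Physics 571, Springer, 2001.
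\bibitem{Je} R. L. Jerrard, Vortex filament dynamics for Gross--Pitaevsky type equations, {\it Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 1 (2002).
\bibitem{JSe} R. L. Jerrard, C. Seis, On the vortex filament conjecture for Euler flows, {\it Arch. Ration. Mech. Anal.} 224 (2017).
\bibitem{JSm} R. L. Jerrard, D. Smets, On the motion of a curve by its binormal curvature, {\it J. Eur. Math. Soc.} 17 (2015).
\bibitem{JSm2} R. L. Jerrard, D. Smets, Dynamics of nearly parallel vortex filaments for the Gross--Pitaevskii equation, arXiv:2006.03827.
\bibitem{JSp} R. L. Jerrard, D. Spirn, Hydrodynamic limit of the Gross--Pitaevskii equation, {\it Comm. Partial Differential Equations} 40 (2015).
\bibitem{SS} E. Sandier, S. Serfaty, {\it Vortices in the Magnetic Ginzburg--Landau Model}, Birkh\"auser, 2007.
\bibitem{Se} S. Serfaty, Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations, {\it J. Amer. Math. Soc.} 30 (2017).
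\end{thebibliography}

\end{document}
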